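\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\codim}{codim}

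\begin{document}

\begin{center}
{\large\bf Recognizing Coulomb branches,\\ and the exceptional rational Cherednik algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

{\small
\begin{quote}
\noindent{\em Abstract.}
We characterize Coulomb branches by their integrable systems. More precisely, we:
(1) prove that a conical symplectic singularity has an equidimensional integrable system with toric generic fiber and a Lagrangian section if and only if it is a Coulomb branch whose matter is allowed to be a virtual representation;
(2) prove that every filtered quantization of such a singularity comes from a choice of masses and is a principal Galois order;
(3) classify the symplectic reflection groups whose quotients stably carry such a system, with or without a section, which excludes all 34 exceptional complex reflection groups; and
(4) construct infinitely many locally simply connected isolated symplectic singularities without continuous symmetries.
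\end{quote}
}

\section{Introduction}

This paper asks which algebras can be studied as quantized Coulomb branches. Building on Kodera and Nakajima \cite{KN}, LePage and Webster \cite{LW} proved that the spherical Cherednik algebra of $G(\ell,p,n)$ is a principal Galois order, and that it can be assembled from line operators in a 3-dimensional gauge theory. They asked whether their results reach the exceptional complex reflection groups, and what other algebras come from such variations on the construction of Braverman, Finkelberg and Nakajima \cite{BFN}. We address both questions by identifying the whole class of spaces involved.

That class is somewhat larger than the one in \cite{BFN}. In place of a representation of the gauge group, we allow any Weyl-invariant multiset of weights, which we call {\bf virtual matter}. Our results are as follows.
\begin{enumerate}
\item Teleman \cite{Tel}, Bielawski and Foscolo \cite{BF} and Webster \cite{WebGeom} reconstruct a given Coulomb branch from its weights and Weyl group. We prove a converse. Suppose that a conical symplectic singularity has a homogeneous equidimensional integrable system with a Lagrangian section, and that the generic fiber is a torus on which the flows are linear. Then it is a Coulomb branch with virtual matter (Theorem \ref{thm:main}). The gauge group and the matter are outputs of the theorem. This is a non-abelian counterpart of Namikawa's characterization of hypertoric varieties \cite{NamToric}.

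\item Webster \cite{WebGT} showed that quantized Coulomb branches are principal Galois orders in the sense of \cite{FO,Har}. We prove that a filtered quantization of a conical symplectic singularity is a principal Galois order, compatibly with its filtration, exactly when it is a quantized Coulomb branch with virtual matter. If one quantization of a singularity has this property, then all do (Theorem \ref{thm:main}). This describes every quantization of every conical Coulomb branch of \cite{BFN}, including those not reached by flavor masses (Corollary \ref{cor:BFN}).

\item We classify the symplectic reflection groups $G$ for which $V/G$, possibly multiplied by a symplectic vector space, carries an integrable system of Coulomb type (Theorem \ref{thm:groups}). Here neither a section nor homogeneity is assumed. No exceptional complex reflection group qualifies. Thus the Coulomb branch and Galois order results of \cite{LW} do not extend to any exceptional group, at any parameter. The Galois order structure does extend to wreath products of binary dihedral groups (Corollary \ref{cor:cherednik}).

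\item Beauville \cite{Bea} asked for isolated symplectic singularities with trivial local fundamental group, beyond minimal nilpotent orbit closures. The first were found in \cite{BBF}. Virtual matter for $SL_3$ gives infinitely many more, whose groups of graded Poisson automorphisms are finite (Proposition \ref{prop:isolated}).
\end{enumerate}

Several of our tools are borrowed. Definition \ref{def:A} is a quantum form of Teleman's gluing of two charts \cite{Tel}, and the elements in Theorem \ref{thm:basis} are Webster's wall-crossing operators \cite{WebSD}. Comparing algebras in codimension one over the base is the method of \cite[\S 5]{BFN}. Spaces attached to data more general than representations appear in \cite{BF,NW,WebGeom}.

Our results have limits. The recognition theorem needs a section, so it does not cover general matter of non-cotangent type. The negative result concerns Galois structures compatible with a filtration (Definition \ref{def:galois}). It has no bearing on the graded lift of category $\cO$, which is also treated in \cite{LW}.

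\section{Background}

\subsection{Symplectic varieties and their quantizations}

We work over $\C$. A {\bf symplectic variety} is a normal affine variety $X$, of dimension $2n$, with a symplectic form $\omega$ on its smooth locus. It is a {\bf symplectic singularity} if $\omega$ extends regularly to a resolution. It is {\bf conical} if $\C[X]$ is non-negatively graded, $\C[X]_0=\C$, and the Poisson bracket has degree $-d<0$. A {\bf filtered quantization} is then a filtered algebra $U$ with $[U_{\le i},U_{\le j}]\subset U_{\le i+j-d}$ and a graded Poisson isomorphism $\gr U\cong\C[X]$.

\begin{theorem}[\cite{Kal,Nam11,Nam15}, {\cite[\S\S 2--3]{Los}}]\label{thm:NL}
Let $X$ be a conical symplectic singularity and $\tilde X\to X$ a $\Q$-factorial terminalization.
\begin{enumerate}
\item The form $\omega$ is symplectic on the smooth locus of $\tilde X$. The components of the singular locus of $X$ have even dimension. Each exceptional divisor maps onto a component of codimension $2$. Near a general point of such a component, $X$ is analytically symplectomorphic to $\C^{2n-2}\times\C^2/C$, with $C\subset SL_2$ finite.
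\item There is a positively graded polynomial ring $Z$ in $\rk\Cl(\tilde X)$ variables and a universal graded Poisson deformation of $\C[X]$ over $Z$. Every graded Poisson deformation over a finitely generated positively graded algebra $B$ is obtained from it by a unique graded map $Z\to B$.
\item The universal deformation has a $Z$-linear filtered quantization. Every $B$-linear filtered quantization of a deformation as in (2) is obtained from it by a filtered map $Z\to B$ whose associated graded is the map in (2).
\end{enumerate}
\end{theorem}

We also need the standard fact that limits of Lagrangian fibers are Lagrangian.

\begin{lemma}\label{lem:isotropic}
Let $M$ be a complex symplectic manifold of dimension $2n$. Let $\pi\colon M\to\C^n$ be holomorphic, with Poisson commuting components and with all non-empty fibers of dimension $n$. If $M_0\subset M$ is a symplectic submanifold, then the fibers of $\pi|_{M_0}$ have dimension at most $\frac12\dim M_0$.
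\end{lemma}
\begin{proof}
Let $D$ be a component of a fiber. Take a general line through $\pi(D)$, with a coordinate $\tau$ vanishing there. Let $M'$ be the normalization of a component of its preimage containing $D$. Then $M'$ has dimension $n+1$ and the general fibers of $\tau$ on $M'$ are isotropic, so $d\tau\wedge\omega=0$ on $M'$. At a general point over $D$ we have $\tau=u^k$ for a local coordinate $u$. Hence $du\wedge\omega=0$, and $D$ is isotropic. Finally, subvarieties of isotropic subvarieties are isotropic \cite[Prop.~1.3.30]{CG}.
\end{proof}

\subsection{Gelfand-Tsetlin systems and Galois orders}

Let $Y$ be a lattice of rank $n$ and $W\subset GL(Y)$ a finite group. Put
\[\ft=Y\otimes\C,\qquad \Gamma=\C[\ft]^W,\qquad L=\C(\ft),\qquad K=L^W.\]
We write $L[Y]=\bigoplus_{\la\in Y}Lz^\la$ for the group algebra and $\partial_\la$ for the derivative along $\la$. We fix a $W$-invariant Euclidean norm on $Y\otimes\R$.

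\begin{definition}
A {\bf Gelfand-Tsetlin (GT) system} of type $(Y,W)$ on a symplectic variety $X$ is a surjective map $X\to\ft/W$ with $n$-dimensional fibers, such that $\C[X]\otimes_\Gamma L\cong L[Y]$ as $L$-algebras, with
\begin{equation}\label{eq:bracket}
\{f,g\}=0,\qquad \{z^\la,f\}=(\partial_\la f)z^\la\qquad (f,g\in L).
\end{equation}
It is {\bf principal} if $W$ is generated by reflections and the $z^\la$ can be chosen so that $w(z^\la)=z^{w\la}$, $\{z^\la,z^\mu\}=0$, and the evaluation $z^\la\mapsto1$ sends $\C[X]$ into $\Gamma$.
\end{definition}

Let $L\rtimes Y$ be the algebra of difference operators on $\ft$, where $(z^\la f)(t)=f(t+\la)$. A {\bf Galois ring} is a subalgebra $\Gamma\subset U\subset(L\rtimes Y)^W$ with $KU=UK=(L\rtimes Y)^W$ \cite{FO}. If its action on $L$ preserves $\Gamma$, it is a {\bf principal Galois order} \cite{Har}. A weight $\psi\in(Y^*)^W$ defines a degree function
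\begin{equation}\label{eq:degree}
\deg\sum x_\la z^\la=\max_\la\big(d\deg x_\la+\psi(\la)\big).
\end{equation}

\begin{definition}\label{def:galois}
A {\bf Galois structure} on a filtered quantization $U$ of $X$ is an identification of $U$ with a Galois ring, such that the filtration is given by \eqref{eq:degree} for some $\psi$ and $\gr U$ is flat over $\Gamma$. It is {\bf principal} if $W$ is generated by reflections and $U$ is a principal Galois order.
\end{definition}

\begin{lemma}\label{lem:symbol}
A Galois structure on $U$ gives a homogeneous GT system on $X$. If the former is principal, so is the latter.
\end{lemma}
\begin{proof}
Taking symbols embeds $\gr U$ in $L[Y]^W$, with the bracket \eqref{eq:bracket} and $\{z^\la,z^\mu\}=0$. Every $\sum_ww(fz^\la)$ with $f$ homogeneous has a non-zero $\Gamma$-multiple in $U$, so $K\cdot\gr U=L[Y]^W$. A flat homogeneous map of cones is surjective and equidimensional. This gives the GT system.

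Since $\psi\in\Gamma$, commutation with $\psi$ grades $U$ by the value of $\psi(\la)$. Let $x\in U$ be homogeneous for this grading. In the principal case $x(1)=\sum x_\la$ is a polynomial. Hence so is its part of degree $\max\deg x_\la$, which is the evaluation of the symbol of $x$.
\end{proof}

\subsection{Toric integrable systems}

On a cone, the base $\ft/W$ need not be specified in advance.

\begin{definition}
A {\bf toric system} on a conical symplectic variety $X$ is a surjective map $\pi\colon X\to\C^n$ with $n$-dimensional fibers, given by homogeneous Poisson commuting functions, such that the geometric generic fiber is isomorphic to a torus on which their Hamiltonian vector fields are translation invariant.
\end{definition}

\begin{proposition}\label{prop:toric}
Every toric system is a GT system in which $W$ is generated by reflections and $\ft^*$ has degree $d$. It is principal if and only if it has a Lagrangian section.
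\end{proposition}
\begin{proof}
In this proof, let $\Gamma$ be the coordinate ring of the base and $K=\Frac\Gamma$. Let $Y$ be the lattice of units modulo constants on the geometric generic fiber. The Galois group of $K$ acts on $Y$ through a finite quotient $W=\operatorname{Gal}(L/K)$, which acts faithfully. By Hilbert's Theorem 90, $\C[X]\otimes_\Gamma L\cong L[Y]$.

Translation invariance says that \eqref{eq:bracket} holds for certain derivations $\partial_\la$ of $L$. These are additive and $W$-equivariant in $\la$, and they span $\operatorname{Der}L$ because $\omega$ is non-degenerate. The $z^{\la+\mu}$-component of the Jacobi identity for $z^\la,z^\mu,f$ reads $[\partial_\la,\partial_\mu]f=0$.

Let $\Lambda$ be the integral closure of $\Gamma$ in $L$. We claim that each $\partial_\la$ preserves $\Lambda$. Let $\cO$ be the localization of $\Lambda$ at a height one prime. Some divisor of $X$ lies over the corresponding divisor in the base. For $f\in\Gamma$, the vector field $\{-,f\}$ is tangent to it. So it does not lower the valuation of this divisor, nor any extension of that valuation to $\Frac L[Y]$. Thus $\partial_\la f=\{z^\la,f\}/z^\la\in\cO$.

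Let $C\subset W$ be the inertia group of $\cO$, which is cyclic of some order $k$. Since $\cO^C$ is \'etale over $\Gamma$, we get $\partial_\la(\cO^C)\subset\cO$, and we may assume $k>1$. Choose a uniformizer $h$ which is an eigenvector of $C$, and put $u=h^k$. Choose also an eigenbasis $\partial_1,\dots,\partial_n$ of $Y\otimes\C$. Then $\partial_1=h^av$ with $0\le a<k$ and $v\in\operatorname{Der}\cO^C$. If $v(u)\in u\cO^C$, then $\partial_1$ preserves $\cO$.

Suppose instead that $v(u)$ is a unit. The 1-forms $\theta_i$ dual to the $\partial_i$ are closed, so the Lie derivative $\mathcal L_v\theta_i$ vanishes for $i>1$. Write $\theta_i=h^c\theta'$, where $\theta'$ is a 1-form over $\cO^C$ not divisible by $u$. Then
\[\frac ck\,\frac{v(u)}u\,\theta'=-\mathcal L_v\theta'\]
is regular, so $c=0$. Thus $C$ acts on the lattice $Y$ fixing a hyperplane. It follows that $k=2$ and $a=1$, and $\partial_1(h)=v(u)/2\in\cO$. The same argument applies to each $\partial_i$, which proves the claim.

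The extension $L/K$ is determined by $\pi$, so a finite cover of $\C^*$ acts on $\Lambda$, with non-negative weights. It acts trivially on $Y$, so the $\partial_\la$ have degree $-d$ and are locally nilpotent. They integrate to an action of the vector group $\ft=Y\otimes\C$ on $\Spec\Lambda$ with a dense orbit. Orbits of unipotent groups on affine varieties are closed, so $\Spec\Lambda\cong\ft$, with the vertex as origin. Thus $\Gamma=\C[\ft]^W$. Since $\Gamma$ is a polynomial ring, $W$ is generated by reflections.

In a principal system, evaluation is a Lagrangian section. Conversely, given such a section, normalize $z^\la$ to equal $1$ on it. Then $w(z^\la)=z^{w\la}$. The bracket $\{z^\la,z^\mu\}$ lies in $Lz^{\la+\mu}$ by the Jacobi identity, and it vanishes on the section, so it is zero.
\end{proof}

\section{Coulomb branches with virtual matter}

\subsection{The presentation by difference operators}

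Assume that $W$ is generated by reflections. Each reflection has the form $s\la=\la-\al(\la)\al^\vee$, with $\al^\vee\in Y$ \emph{primitive} and $\al\in Y^*$. We call these $\al$ the {\bf roots}. They form the root datum of a connected reductive group. Each root is either primitive or twice a primitive vector.

{\bf Virtual matter} is a finite disjoint union $N=\{\chi_i\}$ of $W$-orbits of primitive vectors in $Y^*$, with repetitions allowed. We assign a mass $m_i$ to each $\chi_i$, constant on each of the orbits. Thus the masses are coordinates on $\fm=\C^{N/W}$.

Let $S=\C[\ft\oplus\fm][\hbar]$. The group $\widehat W=Y\rtimes W$ acts on $S$, with $(z^\la f)(t)=f(t+\hbar\la)$, and on $Y\otimes\R$, with $z^\la\eta=\eta-\la$. We call the elements $\al+k\hbar$, for $k\in\Z$, {\bf affine roots}. For $\eta\in Y\otimes\R$, consider the formal product
\[\Pi_\eta=\prod_i\ \prod_{k\in\Z,\ \chi_i(\eta)+k\ge0}(\chi_i+m_i+k\hbar).\]
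Let $\phi(\eta,\eta')\in S$ be the product of the finitely many factors of $\Pi_\eta$ missing from $\Pi_{\eta'}$. The rule $\phi(\eta,\eta')\Pi_{\eta'}=\phi(\eta',\eta)\Pi_\eta$ places all these symbols in a single line over $\Frac S$. The group $\widehat W$ acts semilinearly on this line, by $w\Pi_\eta=\Pi_{w\eta}$.

\begin{definition}\label{def:A}
Let $\cA=\cA(Y,W,N)$ be the algebra of $W$-invariant difference operators $x=\sum x_\la z^\la$ which preserve both $S^W$ and $S^W\Pi_0$, and whose coefficients $x_\la\in\Frac S$ have no pole along $\hbar=0$.
\end{definition}

Let $W_\la$ be the stabilizer of $\la$, and put
\[\rho_\la=\frac{\prod_i\prod_{0\le k<\chi_i(\la)}(\chi_i+m_i+k\hbar)}{\prod_\al\prod_{0\le k<\al(\la)}(\al+k\hbar)}.\]
The numerator is $\phi(0,-\la)$. A {\bf leading coefficient} of $x$ is an $x_\la$ with $\la$ of maximal norm in the support of $x$.

\begin{theorem}\label{thm:basis}
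\begin{enumerate}
\item If $x\in\cA$, then the denominators of its coefficients are products of affine roots, and each leading coefficient $x_\la$ lies in $S^{W_\la}\rho_\la$.
\item For $f\in S^{W_\la}$, there is an $x\in\cA$ with $x_\la=f\rho_\la$, supported in the convex hull of $W\la$. If $f$ is homogeneous, all coefficients of $x$ can be taken homogeneous of the same degree.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose that $x$ maps $S^W$ into $S$. For $g\in S^W$, so does $xg-g(t+\hbar\mu)x$, and this operator has no $z^\mu$ term. Fix $\la$, remove all the other terms in this way, and apply the result to $1$. We find that
\[x_\la\prod_{\mu\ne\la}\big(g_\mu(t+\hbar\la)-g_\mu(t+\hbar\mu)\big)\in S\]
for all $g_\mu\in S^W$, where $\mu$ runs over the support of $x$.

Let $P$ be a prime divisor in $\Spec S$ other than $\hbar=0$. The factor for $\mu$ can be made a unit along $P$ unless $w(t+\hbar\mu)=t+\hbar\la$ on $P$ for some $w\in W$. In that case $w$ is a reflection. Because coroots are primitive, $P$ is then defined by an affine root $\al+k\hbar$, and
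\[\mu=\la-(\al(\la)-k)\al^\vee,\qquad k\ne\al(\la).\]
For this single $\mu$, take $g_\mu$ to be the invariant quadratic form. The factor then vanishes to order exactly one on $P$. So $x_\la$ has poles only along affine roots, and they are simple. If $\la$ has maximal norm, then $|\mu|\le|\la|$. After possibly changing the sign of the affine root, this means $0\le k<\al(\la)$.

Now apply the same argument to the action on $S^W\Pi_0$. It shows that $x_\la\phi(-\la,0)/\phi(0,-\la)$ has no pole along any $\chi_i+m_i+k\hbar$. Hence $\phi(0,-\la)$ divides the numerator of $x_\la$, which proves (1).

(2) Consider the affine roots $\al+k\hbar$ with $0<k<\al(\la)$. Their walls $\al+k=0$ are those strictly separating $0$ from $-\la$. List them as $\beta_1,\dots,\beta_l$, in the order in which a small generic translate of the segment from $0$ to $-\la$ meets their walls. Let $\eta_j$ be the point where the wall of $\beta_j$ meets the segment itself, and let $s_j\in\widehat W$ be the reflection in this wall. Put
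\[D=\phi(0,\eta_1)\,\beta_1^{-1}(1-s_1)\,\phi(\eta_1,\eta_2)\cdots\beta_l^{-1}(1-s_l)\,\phi(\eta_l,-\la)\,z^\la.\]
Each factor preserves $S$. Moreover, $z^\la$ sends $S\Pi_0$ to $S\Pi_{-\la}$, and $\phi(\eta,\eta')$ sends $S\Pi_{\eta'}$ into $S\Pi_\eta$. The operator $\beta_j^{-1}(1-s_j)$ preserves $S\Pi_{\eta_j}$, since $s_j$ fixes $\eta_j$. So $D$ preserves $S\Pi_0$ as well.

Expand the product. The term with no reflections is $\phi(0,-\la)(\beta_1\cdots\beta_l)^{-1}z^\la$, because affine functions are monotone along a segment. Any other term acts on $W$-invariants as a multiple of $z^\mu$, where $-\mu=s_{j_1}\cdots s_{j_r}(-\la)$ is the endpoint of a folding of the segment. Thus $\mu$ is a convex combination of elements of $W\la$ in which $\la$ has a positive coefficient. Folding the corresponding gallery of alcoves shows that fewer than $l$ walls strictly separate $0$ from $-\mu$. So $\mu\ne\la$, and therefore $|\mu|<|\la|$.

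Let $\delta$ and $\delta_\la$ be the products of the positive roots of $W$ and $W_\la$. The operator $\sum_{w\in W}w\circ\delta^{-1}$ sends $S$ to $S^W$ and $S\Pi_0$ to $S^W\Pi_0$. Hence $\sum_ww\circ(f\delta_\la/\delta)D$ acts on invariants as an element of $\cA$. Its coefficient of $z^\la$ is $\pm|W_\la|f\rho_\la$.
\end{proof}

For $m\in\fm$, let $U_m$ and $R_m$ be the specializations of $\cA$ at $m$ with $\hbar=1$ and $\hbar=0$, respectively.

\begin{corollary}\label{cor:basis}
The algebra $\cA$ is free over $S^W$, and $U_m$ is a principal Galois order. The algebra $R_m$ is a finitely generated Poisson subalgebra of $L[Y]^W$, on which evaluation takes values in $\Gamma$. Its leading coefficients at $\la$ form the module $\C[\ft]^{W_\la}\rho_\la$.
\end{corollary}
\begin{proof}
The filtration of $\cA$ by the norm of the support has subquotients $S^{W_\la}\rho_\la$, which are free over $S^W$. Affine roots and the $\rho_\la$ stay non-zero under specialization, so $U_m$ and $R_m$ embed in $(L\rtimes Y)^W$ and $L[Y]^W$. Induction on the norm gives $KU_m=U_mK=(L\rtimes Y)^W$. Everything except finite generation now follows.

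The hyperplanes $\chi_i=0$ cut the dominant chamber into finitely many rational cones $\sigma$. On each of them, $\rho_\la$ is multiplicative in $\la$ at $\hbar=0$. So $\bigoplus_{\la\in\sigma\cap Y}\C[\ft]^{W_\la}\rho_\la z^\la$ is a submodule of a finite module over $\Gamma[\sigma\cap Y]$, and is a finitely generated algebra. Lift generators by Theorem \ref{thm:basis}(2). By induction on the norm, the lifts generate $R_m$.
\end{proof}

A choice of $d$ and $\psi\in(Y^*)^W$ grades $\cA$, with $\ft^*$, $\fm^*$ and $\hbar$ in degree $d$ and $z^\la$ in degree $\psi(\la)$. The induced filtration on $U_m$ is \eqref{eq:degree}, and $\gr U_m=R_0$. So if $R_0$ is conical, then $U_m$ is a filtered quantization with a principal Galois structure.

\subsection{The presentation by valuations}

Fix an irreducible hypersurface $H\subset\ft$, with equation $h$ and local ring $\cO_H$. If $H$ is a hyperplane $\chi+c=0$ with $\chi\in Y^*$ primitive, we take $h=\chi+c$. Otherwise we put $\chi=0$. The pointwise stabilizer $C_H\subset W$ of $H$ is trivial or is generated by a reflection $s$. In the second case we write $\al=j\chi$, with $j\in\{1,2\}$.

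Consider the symplectic form on the field $(\Frac L[Y])^W$, coming either from a GT system or from the standard bracket. A divisorial valuation $\nu$ of $\Frac L[Y]$, with value group $\Z$, is {\bf admissible over $H$} if its center on $\ft$ is $H$, and $\omega$ is regular and non-degenerate at its restriction to $(\Frac L[Y])^W$. For $k\in\Z$, put
\[\nu_k\Big(\sum x_\la z^\la\Big)=\min_\la\big(\ord_Hx_\la+k\chi(\la)\big).\]
If $C_H\ne1$, let $\ep_\pm$ be the multiplicity along $\{h=0,\ z^{\al^\vee}=\pm1\}\subset\ft\times\Spec\C[Y]$.

\begin{lemma}\label{lem:valuations}
\begin{enumerate}
\item For any GT system, a valuation admissible over $H$ has $\nu(h)=1$.
\item If $w(z^\la)=z^{w\la}$ and $\{z^\la,z^\mu\}=0$, then the valuations admissible over $H$ are the $\nu_k$, together with $\ep_+$ if $C_H\ne1$, and also $\ep_-$ if $j=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a basis of $Y$, giving coordinates $t_i,z_i$. By \eqref{eq:bracket}, $\omega^n$ is a constant multiple of $\Omega=\bigwedge_i(dt_i\wedge d\log z_i)$. The inertia group of $\nu$ lies in $C_H$, so it has order $r\le2$. By the Hurwitz formula, $\Omega$ vanishes to order $r-1$ at $\nu$. Up to a unit, $\Omega/h$ is a product of logarithmic and regular 1-forms, so it has at most a simple pole. Thus $\nu(h)\le r$. If $r=2$, then $s$ acts trivially on the residue field and by $-1$ on a uniformizer. Since $sh=-h$, the number $\nu(h)$ is odd.

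(2) Define $\xi\in Y^*$ by $\xi(\la)=\nu(z^\la)$, and put $\tilde z^\la=h^{-\xi(\la)}z^\la$. Then $\nu$ is centered on the smooth scheme $\Spec\cO_H[\tilde z^\la]$, on which $\Omega$ is a volume form. Its log discrepancy there is $r$. If $r=1$, then $\nu$ is the order along $h=0$. If $r=2$, then $\nu$ is the multiplicity along a subvariety of codimension $2$, which $s$ fixes pointwise. Up to sign,
\[\omega=\sum_i dt_i\wedge d\log\tilde z_i+d\xi\wedge\frac{dh}h.\]
This is regular at $\nu$ only if $\xi$ is constant on $H$, that is, $\xi=k\chi$. If $r=1$, we get $\nu=\nu_k$. If $r=2$, then also $s\xi=\xi$, so $\xi=0$. The fixed locus of $s$ is $\{h=0,\ z^{j\al^\vee}=1\}$, so $\nu=\ep_+$, or $\nu=\ep_-$ and $j=2$.

Conversely, $\omega$ is regular at each listed valuation, and invariant regular forms descend. The $\nu_k$ have $r=1$ and the listed $\ep_\pm$ have $r=2$. In both cases $\Omega$ vanishes to order $r-1$, so the descended form is non-degenerate.
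\end{proof}

For a $\Gamma$-subalgebra $R\subset L[Y]^W$, put $R_H=R\otimes_\Gamma\cO_H^{C_H}\subset L[Y]^{C_H}$. This is an \'etale localization, and it determines the localization of $R$ at the prime of $\Gamma$ below $H$. For a set $\Sigma$ of valuations, let $R(\Sigma)$ be the subring of $L[Y]^{C_H}$ on which they are all non-negative.

Given $(N,m)$, let $a$ and $b$ be the numbers of indices $i$ with $\chi_i+m_i=h$ and $\chi_i+m_i=-h$. If $C_H\ne1$, then $a=b$. Define
\begin{equation}\label{eq:Sigma}
\Sigma_H=\begin{cases}
\{\nu_k:-a\le k\le b\}&\text{if }C_H=1,\\
\{\ep_+\}&\text{if }C_H\ne1,\ b=0,\\
\{\ep_+\}\cup\{\nu_k:|k|\le b-1\}&\text{if }j=1,\ b\ge1,\\
\{\ep_+,\ep_-\}\cup\{\nu_k:|k|\le b-2\}&\text{if }j=2,\ b\ge1.
\end{cases}
\end{equation}

\begin{proposition}\label{prop:local}
We have $(R_m)_H=R(\Sigma_H)$, and $\Sigma_H$ contains every valuation admissible over $H$ which is non-negative on $R_m$.
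\end{proposition}
\begin{proof}
For the norm filtration, $\gr R_m=(\bigoplus_\la\C[\ft]\rho_\la z^\la)^W$. Hence $\gr(R_m)_H=(\bigoplus_\la\cO_H\rho_\la z^\la)^{C_H}$. The Poisson algebra $(R_m)_H$ contains the $C_H$-invariant linear functions, so it is the sum of their eigenspaces. If $C_H=1$, this gives $(R_m)_H=\bigoplus_\la\cO_H\rho_\la z^\la$. Since $\ord_H\rho_\la=\max(a\chi(\la),-b\chi(\la))$, both claims follow.

Let $C_H=\{1,s\}$ and write $z=z^{\al^\vee}$. Both $(R_m)_H$ and $R(\Sigma_H)$ are graded by $Y/\Z\al^\vee$, and
\[\ord_H\rho_\la=(b-j)|\chi(\la)|.\]
This is additive on the half-space $\chi\ge0$. So $(R_m)_H$ is generated by $\cO_H^s$, the $z^\la$ with $\chi(\la)=0$, and homogeneous elements with leading term $fz^\la$, where $\chi(\la)=1$ and $\ord_Hf\ge b-j$. If $j=1$, such an element must be $fz^\la+s(f)z^{s\la}$. If $j=2$, we may take $\la=\al^\vee$. Its evaluation lies in $\cO_H^s$, and subtracting this leaves
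\[f\cdot(z-1)+s(f)\cdot(z^{-1}-1).\]
If $b\ge j$, these generators clearly lie in $R(\Sigma_H)$. If $b<j$, their polar parts are $\cO_H^s$-multiples of
\[\frac{z^\la-z^{s\la}}h\quad(j=1),\qquad \frac{z-z^{-1}}h\quad(j=2),\qquad\frac{z-2+z^{-1}}{h^2}\quad(j=2,\ b=0),\]
and these also lie in $R(\Sigma_H)$. Thus $(R_m)_H\subset R(\Sigma_H)$.

For equality, it suffices to show that a leading coefficient of an element of $R(\Sigma_H)$ has order at least $(b-j)|\chi(\la)|$. This is clear if $b\ge j$. If $b<j$, a homogeneous element has the form $z^{s\la}p(z)$, where $p$ is a polynomial of degree $j\chi(\la)$. Let $e$ be the largest pole order of its coefficients. The reduction of $h^ep$ modulo $h$ vanishes to order $e$ at $z=1$, and also at $z=-1$ if $b=1$. So $(b+1)e\le j\chi(\la)$, which is the required bound in each case.

The leading coefficients show that $\nu_k$ is negative somewhere on $(R_m)_H$ if $|k|>b-j$. The last displayed element excludes $\ep_-$ when $b=0$.
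\end{proof}

\begin{corollary}\label{cor:X}
The variety $X_m=\Spec R_m$ is symplectic, and $X_m\to\ft/W$ is a flat principal GT system. The variety $X_0$ is a symplectic singularity.
\end{corollary}
\begin{proof}
Being free over $\Gamma$, the ring $R_m$ is the intersection of its localizations at height one primes of $\Gamma$. By Proposition \ref{prop:local}, it is normal, and $\omega$ is regular and non-degenerate along each of its divisors.

For the last claim we follow Bellamy \cite{Bel}. Let $X^{\mathrm{ab}}$ be the massless variety for $(Y,1,N)$. It is the Coulomb branch of a torus, so it is a symplectic singularity \cite{Bel}, and so is $X^{\mathrm{ab}}/W$ \cite[Prop.~2.4]{Bea}. Proposition \ref{prop:local} gives $\C[X^{\mathrm{ab}}]^W\subset R_0$. Thus $\omega$ is pulled back along a birational morphism $X_0\to X^{\mathrm{ab}}/W$, and it extends to any resolution of $X_0$ which dominates one of the target.
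\end{proof}

We call $X_m$ the {\bf Coulomb branch with virtual matter} $N$ and masses $m$.

\subsection{The recognition theorem}

\begin{theorem}\label{thm:recognition}
Let $X$ be a symplectic variety with a principal GT system of type $(Y,W)$. Then $\C[X]=R_m$ inside $L[Y]^W$, for some virtual matter $N$ and masses $m$.
\end{theorem}
\begin{proof}
Put $R=\C[X]$. For each $H$, let $\Sigma$ be the set of valuations with center $H$ which extend valuations of divisors of $X$. It is finite, non-empty and $C_H$-stable, and its elements are admissible. By normality, $R_H=R(\Sigma)$. We use Lemma \ref{lem:valuations}(2) to show that $R(\Sigma)=R(\Sigma_H)$ for one of the sets \eqref{eq:Sigma}.

If $\chi=0$, then $\Sigma=\{\nu_0\}$ and we take $a=b=0$. If $\chi\ne0$ and $C_H=1$, let $-a$ and $b$ be the least and greatest $k$ with $\nu_k\in\Sigma$. These two valuations determine $R(\Sigma)$. If $a$ or $b$ were negative, then $R_H$ would contain some $z^\la/h$, whose evaluation has a pole. So $a,b\ge0$.

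Suppose that $C_H\ne1$. If $\Sigma$ contains some $\nu_k$, define $b$ so that $b-j$ is the largest such $k$. Then $\nu_{\pm(b-j)}$ determine both $R(\Sigma)$ and $R(\Sigma_H)$. Otherwise $\Sigma$ is $\{\ep_+\}$, $\{\ep_+,\ep_-\}$ or $\{\ep_-\}$. The first two are the cases $b=0$ and $b=1$. The third cannot occur, since $R_H$ would contain $(z+2+z^{-1})/h^2$, whose evaluation has a pole.

The numbers $a,b$ are $W$-equivariant in $H$. They vanish for almost all $H$, because $R$ and $\C[\ft][Y]^W$ are finitely generated $\Gamma$-algebras with the same generic fiber. So they come from a pair $(N,m)$, and $R_H=(R_m)_H$ for every $H$ by Proposition \ref{prop:local}. Both varieties are normal and equidimensional over $\ft/W$. So both rings are the intersections of their localizations at height one primes of $\Gamma$, and $R=R_m$.
\end{proof}

\subsection{Principal Galois orders}

\begin{theorem}\label{thm:main}
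For a conical symplectic singularity $X$, the following are equivalent.
\begin{enumerate}
\item[(a)] $X$ has a toric system with a Lagrangian section.
\item[(b)] $\C[X]\cong R_0$ as graded Poisson algebras, for some $(Y,W,N)$ and $\psi$.
\item[(c)] Some filtered quantization of $X$ has a principal Galois structure.
\item[(d)] Every filtered quantization of $X$ has a principal Galois structure.
\end{enumerate}
In this case, every filtered quantization of $X$ is isomorphic to $U_m$ for some $m\in\fm$, and the base of the universal deformation has dimension $|N/W|-\rk Y^W$.
\end{theorem}
\begin{proof}
Quantizations exist, so (d) implies (c). By Lemma \ref{lem:symbol}, (c) implies (a).

Assume (a). By Proposition \ref{prop:toric} and Theorem \ref{thm:recognition}, $\C[X]=R_m$. When $C_H=1$ and $\chi(\la)=1$, the $\la$ and $-\la$ eigenspaces of $(R_m)_H$ multiply to the ideal $(h^{a+b})$. So the $\C^*$-action preserves the finitely many such $H$ that carry matter, and $m=0$. If $W_\la=1$, the action preserves the module of leading terms $\C[\ft]\rho_\la z^\la$, so $z^\la$ is homogeneous. Such $\la$ generate $Y$, which gives (b).

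Now assume (b). We show that the $U_m$ exhaust the quantizations, which implies (d). Map $\ft^W$ to $\fm$ by $\tau\mapsto(\chi_i(\tau))$, and let $\fm'$ be a linear complement of the image. By Theorem \ref{thm:NL}(2), the family $R_m$ is classified by a homogeneous map $\kappa\colon\fm'\to\Spec Z$.

\emph{The map $\kappa$ is finite.} It suffices to show that $\kappa(m)=0$ implies $m=0$. If $\kappa(m)=0$, then $R_m\cong R_0$ as Poisson algebras. So $R_m$ has a derivation $E$ with
\[E\{f,g\}=\{Ef,g\}+\{f,Eg\}-d\{f,g\}.\]
It extends to the \'etale localizations $(R_m)_H$ and $L[Y]$, and it commutes with $W$. Its component $E_0$ of $Y$-degree zero satisfies the same identity. Applying $E_0$ to $\{z^\la,\xi\}=\xi(\la)z^\la$, for $\xi\in\ft^*$, gives $\partial_\la(E_0\xi)=d\,\xi(\la)$. Hence $E_0\xi=d\,(\xi-\xi(\tau))$ for some $\tau\in\ft^W$.

Let $H=\{\chi_i+m_i=0\}$. If $C_H=1$, then $E_0$ preserves each eigenspace of $(R_m)_H$. So it preserves the ideal $(h^{a+b})$, and thus $(h)$. This says that $m_i=-\chi_i(\tau)$. If $C_H\ne1$, both sides of this equation are zero. So $m$ lies in the image of $\ft^W$, and $m=0$.

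\emph{We have $\dim Z\le|N/W|-\rk Y^W$.} No prime divisor of $\tilde X$ has image of codimension $\ge2$ in $\ft/W$. For divisors of $X$ this holds by flatness. For exceptional divisors, apply Lemma \ref{lem:isotropic} to $\C^{2n-2}\subset\C^{2n}$ in the chart of Theorem \ref{thm:NL}(1). By Proposition \ref{prop:local}, the divisors of $\tilde X$ not dominating the base therefore give distinct $W$-orbits in $\bigcup_H\Sigma_H$.

Over a given orbit of hypersurfaces, the number of these orbits is at most one more than the number of orbits of $N$ lying there. Indeed, if $-\chi\notin W\chi$, the two numbers are $a+b+1$ and $a+b$. If $-\chi\in W\chi$, then \eqref{eq:Sigma} shows that they are at most $b+1$ and exactly $b$. So modulo divisors of elements of $K$, these divisors span a group of rank at most $|N/W|$.

The generic fiber is a torus over $K$, and its Picard group is torsion. So these divisors span $\Cl(\tilde X)\otimes\Q$. The functions $z^\la$ with $\la\in Y^W$ give $\rk Y^W$ further independent relations, because $\C[X]$ has no non-constant units. This proves the bound.

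Since $\dim\fm'\ge|N/W|-\rk Y^W$, all these numbers are equal, and $\kappa^*$ is finite and injective. By Theorem \ref{thm:NL}(3), the family $U_m$ is classified by a filtered map $Z\to\C[\fm']$ with associated graded $\kappa^*$. This map is also finite and injective, so it is surjective on points. Every quantization is a fiber of the universal one, so every quantization is some $U_m$.
\end{proof}

\section{Cherednik algebras}

\subsection{Finite covers}

In this section, GT systems need not be principal or homogeneous.

\begin{lemma}\label{lem:cover}
Let $X$ have a GT system of type $(Y,W)$. Let $X'\to X$ be a normal Galois cover with finite group $G$, \'etale over the smooth locus. Then there are normal subgroups $A\subset G$ and $W'\subset W$ with $G/A\cong W/W'$, and a lattice $Y'\supset Y$ with $Y'/Y$ dual to $A$, such that $X'$ has a $G$-equivariant GT system of type $(Y',W')$ lifting the given one. In particular, $A$ is abelian.
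\end{lemma}
\begin{proof}
Let $F=\Frac L[Y]$, and let $M$ be the compositum of $F$ and $\C(X')$. Put $A=\operatorname{Gal}(M/F)$ and $W'=\operatorname{Gal}(M/\C(X'))$. Then $G/A\cong W/W'$. By normality $\C[\ft]^{W'}\subset\C[X']$. The resulting map $X'\to\ft/W'$ is equivariant, hence surjective, and has $n$-dimensional fibers.

Let $L'$ be the algebraic closure of $L$ in $M$, a Galois extension of $L$. Over any hypersurface $H\subset\ft$, there is a valuation of $F$ extending that of a divisor of $X$. It is unramified in $M$, and it has $\nu(h)=1$ by Lemma \ref{lem:valuations}(1). So $L'/L$ is unramified along every $H$. By purity and the simple connectivity of $\ft$, we get $L'=L$.

Thus $\C[X']\otimes_{\C[\ft]^{W'}}L$ defines a geometrically connected \'etale cover of the torus $\Spec L[Y]$, with group $A$. Over $\bar L$ it is an isogeny, so its ring is $\bar L[Y']$. The lines $\bar Lz^\la$ are the eigenspaces of the brackets with $\ft^*$, so they are defined over $L$.
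\end{proof}

\subsection{Symplectic reflection groups}

Let $G\subset Sp(V)$ be a finite group generated by symplectic reflections, that is, by elements with $\codim V^s=2$. It is a product of irreducible factors $G_0\subset Sp(V_0)$. A complex reflection group on $\fh$ is viewed as acting on $\fh\oplus\fh^*$.

\begin{theorem}\label{thm:groups}
The following are equivalent.
\begin{enumerate}
\item $V/G\times\C^{2k}$ has a GT system for some $k\ge0$.
\item Each irreducible factor $G_0$ either normalizes a maximal torus of $Sp(V_0)$, or is a symmetric group acting on two copies of its reflection representation.
\end{enumerate}
They fail whenever some factor is an exceptional complex reflection group.
\end{theorem}
\begin{proof}
Assume (2). After adding a trivial summand $\C^2$ for each symmetric group factor, $G$ normalizes a maximal torus $T$. The moment map of $T$ then gives a GT system on $V/G$. Here $Y$ is the character lattice of $T/(G\cap T)$ and $W=G/(G\cap T)$.

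Assume (1), absorb $\C^{2k}$ into $V$, and apply Lemma \ref{lem:cover} to $V\to V/G$.

\emph{Step 1: a rank inequality.} Let $W''\subset W'$ be the subgroup generated by reflections. The map $\ft/W''\to\ft/W'$ is \'etale in codimension one. By equidimensionality, its pullback gives an irreducible cover of $V$ with the same property. Such a cover is trivial, so $W'=W''$.

The stabilizer in $W$ of a chamber of $W'$ is therefore a complement to $W'$. This gives a homomorphism $\sigma\colon G\to GL(Y)$ with kernel $A$. We claim that for every subgroup $P\subset G$,
\begin{equation}\label{eq:rank}
\codim\ft^{\sigma(P)}\le\tfrac12\codim V^P.
\end{equation}
By Lemma \ref{lem:isotropic}, $(\ft/W')^P$ has dimension at least $\frac12\dim V^P$. Its preimage in $\ft$ is a finite union of subspaces defined over $\R$. A real point of this preimage has a unique $W'$-conjugate in the closed chamber, and $\sigma(P)$ fixes that conjugate. This proves \eqref{eq:rank}.

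Fix a factor $G_0$, with $\dim V_0=2r$, and put $A_0=A\cap G_0$. By \eqref{eq:rank}, $\sigma$ sends each symplectic reflection to a reflection or the identity, and $\sigma(G_0)$ is a Weyl group of rank at most $r$. Group the eigenspaces of $A_0$ on $V_0$ according to pairs $\{\theta,\theta^{-1}\}$ of characters. This splits $V_0$ into orthogonal symplectic blocks, which $G_0$ permutes transitively. We will use the theorem of Borel and Serre \cite{BS} that a finite supersolvable subgroup of a connected reductive group normalizes a maximal torus.

\emph{Step 2: several blocks.} Some symplectic reflection $s$ moves a block. Then $1-s$ is injective on that block, so the blocks are planes $V_1,\dots,V_r$. Such an $s$ is an involution exchanging two planes and fixing the others pointwise. These transpositions generate the symmetric group on the blocks. So we can identify the planes in such a way that $G_0$ contains the permutation group $S_r$.

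If $\theta\ne\theta^{-1}$, then $G_0$ permutes the $2r$ eigenlines of $A_0$, and so normalizes a maximal torus. Otherwise $A_0\subset\{\pm1\}^r$. Let $P\subset G_0$ be the subgroup acting trivially on $V_3,\dots,V_r$. By \eqref{eq:rank}, $\sigma(P)$ is cyclic or dihedral. Also $A_0\cap P\subset\{\pm1\}^2$, and $(-1,-1)$ commutes with $P$. Hence $P$ is supersolvable.

Let $Q\subset Sp(V_1)$ be the image of the stabilizer of $V_1$ in $P$. It is supersolvable, so it normalizes a maximal torus. We have $P\subset Q\wr S_2$, and each symplectic reflection of $G_0$ is $S_r$-conjugate into $P$. Thus $G_0\subset Q\wr S_r$ normalizes a maximal torus.

\emph{Step 3: one block.} Now $A_0$ is cyclic, and its non-trivial elements fix no non-zero vector of $V_0$. If $r\le2$, then $G_0$ is supersolvable and we are done.

Let $r\ge3$. Any two symplectic reflections have a common fixed vector, so $\sigma$ is injective on the subgroup they generate. In particular, $\sigma$ maps the symplectic reflections injectively to reflections. The image is a conjugation-stable generating set of $\sigma(G_0)$, so it contains every reflection. The lifts $s_i$ of the simple reflections satisfy the Coxeter relations. Their conjugates under the group they generate account for all symplectic reflections of $G_0$. Thus $G_0\cong\sigma(G_0)$, and its rank is $r$ because $V_0^{G_0}=0$.

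Choose an invariant quaternionic Hermitian structure on $V_0$, and unit vectors $v_i$ negated by the $s_i$. The Dynkin diagram has no cycles, so we can make the inner products of distinct $v_i$ real and non-positive. Since $s_is_j$ has order $m_{ij}\in\{2,3,4,6\}$, these products equal $-\cos(\pi/m_{ij})$. So $G_0$ is an irreducible Weyl group acting on two copies of its reflection representation. Types $A$, $B$, $C$ and $D$ satisfy (2).

\emph{Step 4: types $E$ and $F$ do not occur.} Suppose $G_0$ has one of these types. Let $\fh\subset\ft^*$ be the span of the roots of $\sigma(G_0)$. It is the only non-trivial constituent of $\ft^*$ under $G_0$.

The group $G_0$ permutes the simple roots of $W'$. If it did so non-trivially, their span would be a faithful permutation module with irreducible non-trivial part, on which reflections act as transpositions. This happens only in type $A$. So $G_0$ fixes these roots, $W'$ fixes $\fh$, and $\fh\subset\C[V]$. By \eqref{eq:bracket}, these functions generate a non-trivial action of a torus $T$ on $V$. It is normalized by $G_0$, and $\operatorname{Lie}T=\fh$.

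By Smith theory \cite[Ch.~III]{Bre}, $V^T$ is non-empty and acyclic, and each reflection $s\in G_0$ fixes a point of it. So the tangent weights of $T$ along $V^T$ are constant, and they form a $G_0$-stable multiset. At a point fixed by $s$, the fixed space of $s$ has codimension $2$. Hence $s$ moves at most $4$ of the weights.

However, the groups $F_4,E_6,E_7,E_8$ have $24,36,63,120$ reflections, and their proper parabolic subgroups have at most $9,20,36,63$. So each non-zero weight is moved by more than two fifths of the reflections. Its orbit has at least $24$ elements. By averaging, some reflection moves more than $4$ weights. This contradiction proves (2).

Finally, let $G_0$ be an exceptional complex reflection group. It is primitive, so $A_0$ consists of scalars on its reflection representation, and there is one block. If $r=2$, then $G_0$ modulo its center is $A_4$, $S_4$ or $A_5$, and none of these is supersolvable. If $r\ge3$, then $G_0$ is not a classical Weyl group. Steps 3 and 4 exclude both cases.
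\end{proof}

\subsection{Spherical subalgebras}

The spherical subalgebras $e\mathsf H_ce$ of the symplectic reflection algebras of $G$ at $t=1$ are filtered quantizations of $V/G$ \cite{EG}. For complex reflection groups, they are the spherical rational Cherednik algebras.

\begin{corollary}\label{cor:cherednik}
\begin{enumerate}
\item If $G$ is an exceptional complex reflection group, then $e\mathsf H_ce$ has no Galois structure, for any $c$. The same holds after tensoring with a Weyl algebra.
\item If $G$ is $G(\ell,p,n)$ or the wreath product of a binary dihedral group with $S_n$, acting on $\C^{2n}$, then every $e\mathsf H_ce$ is isomorphic to an algebra $U_m$. In particular, it is a principal Galois order.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Lemma \ref{lem:symbol} and Theorem \ref{thm:groups}. For (2), the invariant polynomials in the $t_i=x_iy_i$ form a toric system. For $G(\ell,p,n)$, a Lagrangian section is given by $x_1=\dots=x_n=1$. In the binary dihedral case, one is given by $y_i=\sqrt{-1}\,x_i$, since $G$ contains $\{\pm1\}^n$ and the element $(x_i,y_i)\mapsto(y_i,-x_i)$ preserves this subspace. Now apply Theorem \ref{thm:main}.
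\end{proof}

For $G(\ell,p,n)$, with the parameters considered there, the Galois order property is due to \cite{LW}. Our description explains the line operators of that paper. Here $z^\la=x^\la$ and $Y=\ell\Z^n+\Z\frac\ell p(1,\dots,1)$, which is the cocharacter lattice of $GL_n/\mu_p$. Up to a scalar, $\rho_\la=\prod_it_i^{\max(0,-\la_i)}$. So, apart from weights cancelling the roots, the matter is $\ell/p$ copies of the $p$th Adams operation applied to $(\C^n)^*$. For $n,p>1$ this is a virtual representation of $GL_n/\mu_p$ and not an actual one.

\section{Relationship to quantum field theory}

\subsection{Gauge theories of cotangent type}

Let $\mathcal M$ be the Coulomb branch of a connected reductive group $\mathbf G$ and a representation $\mathbf N$. Let $Y$ be the cocharacter lattice and $W$ the Weyl group of $\mathbf G$. By \cite[\S\S 5--6]{BFN}, $\mathcal M$ is a symplectic variety, faithfully flat over $\ft/W$, with generic fiber $\Spec L[Y]^W$. It receives a map from the Coulomb branch of $(\mathbf G,0)$, which is a group scheme over $\ft/W$. The unit section of that group scheme makes $\mathcal M\to\ft/W$ a principal GT system.

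So $\C[\mathcal M]=R_0$ for some virtual matter $N$. We can read off $N$ from the leading terms in \cite[\S 6]{BFN}. Up to an overall sign, each non-zero weight $k\chi$ of $\mathbf N$, with $\chi$ primitive and $k>0$, contributes $k$ copies of $\chi$. Each root of $\mathbf G$ whose coroot lies in $2Y$ contributes one copy of itself.

\begin{corollary}\label{cor:BFN}
\begin{enumerate}
\item If $\mathcal M$ is conical for a grading \eqref{eq:degree}, then its filtered quantizations are exactly the algebras $U_m$. They depend on $|N/W|-\dim Z(\mathbf G)$ parameters.
\item If $G$ is an exceptional complex reflection group, then $V/G\times\C^{2k}$ is not Poisson isomorphic to any $\mathcal M$, nor to a finite Galois cover of one which is \'etale over the smooth locus.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) follows from Corollary \ref{cor:X} and Theorem \ref{thm:main}. Part (2) follows from Lemma \ref{lem:cover} and Theorem \ref{thm:groups}.
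\end{proof}

The flavor symmetry gives one mass for each irreducible summand of $\mathbf N$. Part (1) gives one for each Weyl orbit in $N$, which is usually many more.

\subsection{New isolated singularities}

Let $Y$ be the coroot lattice of $SL_3$ and $W=S_3$. Let $N=W\chi$, where $\chi$ is a primitive regular weight outside the root lattice. Take $d=1$ and $\psi=0$.

\begin{proposition}\label{prop:isolated}
If $|\chi|$ is large, then $X_0$ is a conical isolated symplectic singularity of dimension $4$. Its smooth locus is simply connected, and its group of graded Poisson automorphisms is finite. Infinitely many Hilbert series arise in this way.
\end{proposition}
\begin{proof}
We have $2\deg\rho_\la=\sum_w|\chi(w\la)|-\sum_\al|\al(\la)|$. Its minimum over $\la\ne0$ tends to infinity with $|\chi|$. So $R_0$ is conical and agrees with $\Gamma$ up to a degree which tends to infinity. This gives the last claim. It also shows that there are no functions of degree $1$. A Poisson vector field of degree $0$ is Hamiltonian for such a function, so the automorphism group is finite. In particular, $X_0$ is not a vector space, so it is singular.

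The six lines $w\chi=0$ are distinct from each other and from the root lines. Over one of them, $(R_0)_H\cong\cO_H[x,y,u^{\pm1}]/(xy-h)$. Over a root line, $(R_0)_H\otimes_{\cO_H^s}\cO_H=\cO_H[Y][(z^{\al^\vee}-1)/h]$. Both rings are regular. By homogeneity, the singular locus lies over $0$. Lemma \ref{lem:isotropic} and Theorem \ref{thm:NL}(1) exclude a component of dimension $2$, so the singularity is isolated.

The fundamental group of the smooth locus is finite \cite{Bra}. Apply Lemma \ref{lem:cover} to the universal cover. Each reflection generates the inertia group of a valuation $\ep_+$, which comes from a divisor of $X_0$. The cover is unramified there, so $W'=W$ and $G=A$. The actions of $W$ and $A$ then commute, so $W$ acts trivially on $Y'/Y$. This means that $\al(Y')\subset\Z$ for all roots $\al$.

The valuations $\nu_0$ and $\nu_{-1}$ over $\chi=0$ also come from divisors of $X_0$, so they are unramified. They differ by $\chi(\la)$ on $z^\la$, so $\chi(Y')\subset\Z$. The roots and $\chi$ generate $Y^*$. Hence $Y'=Y$, and the cover is trivial.
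\end{proof}

\end{document}
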